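\documentclass[a4paper,12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\iI}{\mathcal{I}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\la}{\lessapprox}

\begin{document}

\title{Weak universality of dynamical $\Phi^4_3$:\\ Lipschitz potentials and general finite range noise}
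\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study weakly nonlinear phase coexistence models on the three dimensional torus, driven by a stationary noise with finite range of dependence and moments of all orders. We prove convergence to the dynamical $\Phi^4_3$ model near a pitchfork bifurcation of the averaged potential, for every locally Lipschitz potential whose derivative grows at most polynomially. The reaction term may thus be merely measurable; more than three derivatives were previously required, even for Gaussian noise. Neither the noise nor the potential has to be symmetric, provided that an external field is tuned as well.
\end{abstract}

\section{Introduction}

Let $\xi$ be space-time white noise on $\R\times\T^3$ and let $\lambda>0$. The dynamical $\Phi^4_3$ model is the formal equation
\[
\partial_t\Phi=\Delta\Phi-\lambda\Phi^3+\xi .
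\]
Its solutions are defined by mollifying $\xi$, adding a diverging linear counterterm and passing to the limit \cite{Hai14,CC18,Kup16}, and they exist for all time \cite{MW17}. The finite part of the counterterm is free. This gives a family of limits $\Phi^4_3(\lambda,b)$, $b\in\R$, whose parametrisation we fix in Section~\ref{sec:limit}.

Following the work of Hairer and Quastel on the KPZ equation \cite{HQ18}, Hairer and Xu \cite{HX18} obtained this family from microscopic models of the form
\begin{equation}\label{eq:micro}
\partial_tu=\Delta u-\eps\big(V_\theta'(u)-\fh\big)+\zeta\qquad\text{on }\R_+\times(\eps^{-1}\T)^3 .
\end{equation}
They took an even polynomial $V_\theta$, a smooth Gaussian field $\zeta$ and external field $\fh=0$, and proved that
\begin{equation}\label{eq:rescaled}
u_\eps(t,x)=\eps^{-1/2}u(t/\eps^2,x/\eps)
\end{equation}
converges when $\theta$ is tuned close to a bifurcation of an averaged potential. Shen and Xu \cite{SX18} extended this to symmetric non-Gaussian noises with finite range of dependence.

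Later results go in two directions. For general noise, Duch \cite{Duc} treated polynomial nonlinearities in the whole subcritical regime, with all relevant coefficients tuned. For Gaussian noise, Furlan and Gubinelli \cite{FG19} treated forces $V'$ with about nine derivatives. Kong and Zhao \cite{KZ}, building on \cite{HX19}, lowered this to $V'\in\cC^{3+}$ for odd $V'$. They describe this threshold as heuristically optimal for the existing approach, and expect new ideas to be needed below it. Gabriel and Tempelmayr \cite{GT26} proved convergence of models for analytic odd forces and long range noises satisfying a spectral gap inequality. Other smoothing mechanisms and the whole space are considered in \cite{EX,ZZ23}. For KPZ, non-polynomial nonlinearities with Poisson noise are treated in \cite{KWX}, and Lipschitz nonlinearities with a Gaussian invariant measure in \cite{GP16,Yan23}.

The purpose of this article is to remove all smoothness assumptions on the force, together with the symmetry assumptions, for the noises of \cite{SX18}.

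There are two difficulties. First, finite range of dependence comes with no Malliavin calculus, and the cumulant expansions of \cite{HS17,SX18} apply only to polynomials. Second, the usual argument writes $u=\Psi+v$, where $\Psi$ solves the linear equation, and expands $V'(\Psi+v)$ to third order in $v$. We cannot expand even to first order. Nor can we smooth $V'$ without consequences, since errors of size $\eps^{3/2}$ in the force survive in the limit.

For the first difficulty we use an elementary multiscale inequality, Lemma~\ref{lem:multi}, which replaces all diagrammatic estimates. For the second, we show that the characteristic functions of $\Psi$ decay rapidly, even conditionally on the past and even if the noise is discrete (Lemma~\ref{lem:char}). This yields a first order Taylor formula for measurable functions of $u$, valid against test functions and with an error much smaller than $\eps^{3/2}$ (Proposition~\ref{pr:taylor}). The high frequencies of $V'$ then act as a negligible extra noise, and shift two renormalisation constants.

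We write $z=(t,x)$ and $|z|=\max(|t|^{1/2},|x_1|,|x_2|,|x_3|)$. Distances and open balls $B(z,r)$ refer to this metric. Our assumptions are as follows.

\begin{assumption}\label{ass:noise}
We are given random fields $\zeta^0$ on $\R\times\R^3$ and $\zeta=\zeta^\eps$ on $\R\times(\eps^{-1}\T)^3$, which have the same law on $\R\times[0,\frac1{2\eps}]^3$. Each of them satisfies the following.
\begin{enumerate}
\item It is stationary, centred and continuous, and has moments of all orders.
\item Its covariance function integrates to $1$.
\item Its restrictions to any two sets at distance at least $1$ are independent.
\end{enumerate}
\end{assumption}

Let $\mu$ be the one-point law of the centred stationary solution of $\partial_t\Psi^0=\Delta\Psi^0+\zeta^0$, and set $\langle f\rangle(x)=\int f(x+y)\,\mu(dy)$. We shall see that $\mu$ always has a Schwartz density. Hence $\langle f\rangle$ is smooth for every Borel function $f$ of polynomial growth.

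\begin{assumption}\label{ass:potential}
The map $(\theta,x)\mapsto V_\theta(x)$ is continuous. Each $V_\theta$ is locally Lipschitz, and $V'_\theta$ is a Borel version of its derivative with $|V_\theta'(x)|\le C(1+|x|)^m$ for some fixed $C$ and $m\ge3$. The function $\langle V\rangle$ is smooth in $(\theta,x)$ near the origin, and at the origin
\[
\partial_x\langle V\rangle=\partial_x^2\langle V\rangle=\partial_x^3\langle V\rangle=0,\qquad
\lambda:=\tfrac16\partial_x^4\langle V\rangle>0,\qquad
\beta:=\partial_\theta\partial_x^2\langle V\rangle<0 .
\]
\end{assumption}

If $V_\theta$ is even and the noise is symmetric, the odd derivatives vanish automatically and this is the pitchfork condition of \cite{SX18}.

By a \emph{solution} of \eqref{eq:micro} we mean a continuous mild solution, defined up to its explosion time and adapted to the filtration $(\fF_t)$ of $\zeta$. Let $\cC^\eta$ be the closure of the smooth functions in the H\"older--Besov space of exponent $\eta$ on $\T^3$. Our initial data are deterministic and satisfy
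\begin{equation}\label{eq:data}
u_\eps(0,\cdot)\to\Phi_0\ \text{ in }\cC^\eta,\qquad \|u_\eps(0,\cdot)\|_\infty\lesssim\eps^{\eta},\qquad \eta=-\tfrac12-\kappa ,
\end{equation}
where $\kappa>0$ is any number below a threshold depending only on $m$.

\begin{thm}\label{th:main}
Suppose that Assumptions \ref{ass:noise} and \ref{ass:potential} hold, and let $b\in\R$. There exist
\[
\theta=\frac{3\lambda^2}{32\pi^2\beta}\,\eps|\log\eps|+\oO(\eps),\qquad \fh=\oO(\eps|\log\eps|)
\]
with the following property. For any solutions $u$ of \eqref{eq:micro} satisfying \eqref{eq:data} and any $T_0>0$, the probability that $u_\eps$ explodes by time $T_0$ tends to zero, and $u_\eps$ converges in law in $\cC([0,T_0],\cC^\eta)$ to the solution of $\Phi^4_3(\lambda,b)$ started from $\Phi_0$. If $V_\theta$ is even and the noise is symmetric, then $\fh=0$.
\end{thm}

Theorem~\ref{th:general} below is more general. It allows the force to depend arbitrarily on $\eps$, subject to a uniform growth bound and four scalar conditions.

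\begin{rmk}
If $V_\theta'$ is locally Lipschitz, then \eqref{eq:micro} has exactly one solution. For rougher forces we assert neither existence nor uniqueness; the theorem applies to every solution.
\end{rmk}

\begin{rmk}
Suppose the noise is symmetric and the density $p$ of $\mu$ satisfies $p''(0)<0$, as it does for Gaussian noise. Then the double parabola $V_\theta(x)=(p(0)-\theta)x^2-|x|$, whose force is discontinuous, satisfies Assumption~\ref{ass:potential} with $\lambda=-p''(0)/3$ and $\beta=-2$.
\end{rmk}

\begin{rmk}
Without symmetry, one does not expect a $\Phi^4_3$ limit from tuning $\theta$ alone \cite{HX18,SX18}. Under Assumption~\ref{ass:potential}, the one further parameter $\fh$ suffices. Asymmetric models with additional tuned parameters also appear in \cite{FG19,Duc}.
\end{rmk}

Several ingredients come from elsewhere. Treating derivatives of the force at $\Psi$ as noises, and the form of the renormalisation constants, go back to \cite{FG19,HX19}. Splitting the force into a smooth part and a remainder is used in \cite{HX19,KZ}. Deleting the noise near a point to create independence is the Stein--Tikhomirov device \cite{Tik80}. Telescoping over ranges of dependence is familiar in stochastic homogenisation \cite{AKM19}, and our induction on the rank resembles the spectral gap induction of \cite{LOTT24}. Freezing the drift a short time in the past is standard in regularisation by noise \cite{Dav07,CG16,Le20}. The identification of the limiting model follows the idea of the diagonal argument in \cite{HS17}.

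Section~\ref{sec:linear} studies the linear field and the averaged force, and Section~\ref{sec:abstract} sets up the abstract equation. Section~\ref{sec:bounds} bounds the models built from smooth forces and computes the renormalisation constants. Section~\ref{sec:high} deals with the high frequencies of the force. The convergence theorems are proved in Section~\ref{sec:limit}.

\section{The linear field and the averaged force}\label{sec:linear}

\subsection{Notation and moment bounds}

We work in microscopic variables except in Section~\ref{sec:abstract}, and regard functions on the torus as periodic. The symbols $\nabla$ and $\Delta$ act in space, $|k|$ is the parabolic degree of a multi-index, and $|z|_e$ is the Euclidean norm of $z\in\R^4$. For a random variable, $\|\cdot\|_p$ is the $L^p$ norm. We write $\E_t=\E[\,\cdot\,|\fF_t]$, and $\oO(\eps^\infty)$ denotes a quantity smaller than every power of $\eps$.

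Let $\lL=\partial_t-\Delta+\eps^2$ and let $P$ be its fundamental solution on $\R^4$. Fix a smooth $\chi_0$ that equals $1$ on $B(0,\frac12)$ and is supported in $B(0,1)$. Scales $r,s$ are powers of two not exceeding $\Lambda=1/(4\eps)$. We assume for convenience that $\eps$ is a power of two; otherwise one takes the scales in $2^{\mathbf Z}/\eps$ and lets the one in $[1,2)$ play the role of $1$. Set
\[
K_s(t,x)=\chi_0(t/s^2,x/s)P(t,x),\qquad J_1=K_1,\qquad J_s=K_s-K_{s/2}\quad(s\ge2).
\]
Then $\lL K_s=\delta_0-\rho_s$, where $\rho_s$ is a smooth test function at scale $s$ supported in positive times. We write $\rho=\rho_1$, so that $\int\rho=1+\oO(\eps^2)$. Finally, let
\[
\Psi=P*\zeta,\qquad\Psi_s=K_s*\zeta,\qquad\Psi_{>s}=\Psi-\Psi_s .
\]

The unit cubes $C$ can be divided into boundedly many families, each carrying independent pieces of noise. The Marcinkiewicz--Zygmund inequality therefore gives $\|\int g\zeta\|_p^2\lesssim\sum_C(\int_C|g|)^2$. Consequently
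\begin{equation}\label{eq:psi}
\|\Psi(z)\|_p\lesssim1,\qquad\|D^k\Psi_{>s}(z)\|_p\lesssim s^{-1/2-|k|}\quad(s\ge1).
\end{equation}
By interior parabolic $L^q$ estimates, $\|\Psi\|_{L^\infty(B)}$ and $\|\nabla^2\Psi\|_{L^q(B)}$ have bounded moments of all orders, for unit balls $B$ and $q<\infty$. Kolmogorov's criterion shows in the usual way that $\Psi$, rescaled as in \eqref{eq:rescaled}, is tight in $\cC([0,T_0],\cC^\eta)$.

We use the parameters
\[
L=\eps^{-\kappa},\qquad T=64L^2,\qquad N_0=L^7,\qquad N_1=\eps^{-5/7},\qquad N_2=\eps^{-5/3},
\]
with the $N_i$ rounded up to powers of two. We write $A\la B$, or $A=\tO(B)$, if $|A|\lesssim\eps^{-C\kappa}B$ with $C$ depending only on $m$. The constant implicit in $\lesssim$ may depend on $\kappa$ and on the order of the moment considered.

\begin{lem}\label{lem:mart}
Let $p\ge2$ and $S>0$, and let $Z(t)$ be $\fF_{t+S}$-measurable. Suppose that the $L^p$ norms of $\E_{t-S}Z(t)$, $(\E_{t-S}Z(t)^2)^{1/2}$ and $Z(t)$ are at most $A_1$, $A_2$ and $A_3$ respectively. For an interval $I$ and $n=1+|I|/S$,
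\[
\Big\|\frac1{|I|}\int_IZ(t)\,dt\Big\|_p\lesssim A_1+A_2n^{-1/2}+A_3n^{-1+1/p}.
\]
\end{lem}
\begin{proof}
Along any progression of step $2S$, the variables $Z(t)-\E_{t-S}Z(t)$ are martingale differences $d_k$. Apply the Burkholder--Rosenthal inequality \cite{Bur73},
\[
\Big\|\sum d_k\Big\|_p\lesssim\Big\|\Big(\sum\E[d_k^2\,|\,\text{past}]\Big)^{1/2}\Big\|_p+\Big(\sum\|d_k\|_p^p\Big)^{1/p},
\]
and average over the progressions.
\end{proof}

\subsection{Characteristic functions}

In the next lemma, $\nu$ is a real linear combination of values and spatial first derivatives at no more than $n$ points. Its norm $\|\nu\|$ is taken with respect to the Euclidean $\cC^1$ norm on the $1$-neighbourhood of these points. Let $\mathcal Q_z$ consist of the five functions
\[
e^{-\eps^2t},\qquad e^{-\eps^2t}x_i\quad(i=1,2,3),\qquad e^{-\eps^2t}(t+x_1^2/2),
\]
in coordinates centred at $z$. They are annihilated by $\lL$.

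\begin{lem}\label{lem:char}
Let $1\le\ell\le1/(10\eps)$, $z=(t,x)$ and $\|\nu\|\le\ell^B$. Suppose that $\nu=\nu_0+\nu_1$, with $\nu_0$ supported within distance $\ell$ of $z$ and $\nu_1$ supported outside $B(z,4\ell)$. If $|\nu_0(q)|\ge\ell^6$ for some $q\in\mathcal Q_z$, then for every $A$, almost surely,
\[
\big|\E_{t-16\ell^2}\,e^{i\nu(\Psi)}\big|\le C(n,A,B)\,\ell^{-A}.
\]
\end{lem}
\begin{proof}
We may assume that $\ell$ is large. Write $\nu(\Psi)=\int g\zeta$, so that $\int g\,\lL f=\nu(f)$ for test functions $f$. We first find a large ball on which $g$ is small, slowly varying, and not too small.

Take for $f$ the product of $q$ with a cutoff that equals $1$ on $B(z,2\ell)$ and is supported in $B(z,3\ell)$. Then $\lL f$ is supported in the annulus between these balls, and $\int|\lL f|\lesssim\ell^5$. Hence $|g|\ge1$ at some point of the annulus. From this point, move by at most $\ell/2$ along the first spatial axis, to a point whose first coordinate is at distance at least $\ell/(4n)$ from those of all points in the support of $\nu$. Then move forward in time until far beyond this support, where $g=0$. Within distance $c\ell$ of this path we have $|D^kg|\lesssim_k\ell^{B-|k|}$.

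By continuity, some ball of radius $\sqrt\ell$ centred on the path has $\sup|g|=1/\ell$. On this ball, Taylor's formula shows that $g$ is within $\ell^{-10}$ of a polynomial whose degree depends only on $B$. By equivalence of norms on such polynomials, the ball contains a ball $B_*$ of radius $c\sqrt\ell$ on which $g$ has constant sign, $|g|\ge1/(2\ell)$, and $g$ oscillates by $\oO(\ell^{-3/2})$ on unit balls.

Choose $k$ balls $B_j\subset B_*$ of radius $c_k\sqrt\ell$, at distance at least $3$ from each other and from the complement of $B_*$. For $y\in B_j$ set
\[
Z(y)=\zeta(y)\exp\Big(-i\int_{B(y,1)}g\zeta\Big),\qquad Z_j=\int_{B_j}Z\Big/\int_{B_j}\E Z .
\]
The normalisation of the covariance gives $\E Z(y)=-ig(y)+\oO(\ell^{-3/2})$. Thus the mean of $\int_{B_j}Z$ has modulus at least $c\ell^{3/2}$, while its standard deviation is $\oO(\ell^{5/4})$. Therefore $\E|1-Z_j|\lesssim\ell^{-1/4}$.

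Now $Z(y)e^{i\nu(\Psi)}$ is the product of $\zeta(y)$ and a function of the noise outside $B(y,1)$. Let $X$ be bounded and $\fF_{t-16\ell^2}$-measurable. It follows that $\E[Xe^{i\nu(\Psi)}\prod_{j\in I}Z_j]=0$ for every nonempty $I$. Since $X,Z_1,\dots,Z_k$ are independent,
\[
\big|\E Xe^{i\nu(\Psi)}\big|=\Big|\E Xe^{i\nu(\Psi)}\prod_j(1-Z_j)\Big|\lesssim\ell^{-k/4}\,\E|X| .
\]
Take $k\ge4A$.
\end{proof}

\begin{cor}\label{cor:char}
Let all frequencies below be at most $\eps^{-2}$ in modulus.
\begin{enumerate}
\item[(a)] Suppose the times of $z$ and $z'$ are at least $t_0+T/4$, and let $\Theta=|\omega+\omega'|+|\omega'|(1\wedge|z-z'|_e)$. For every $A$,
\[
\big|\E_{t_0}e^{i\omega\Psi(z)+i\omega'\Psi(z')}\big|\lesssim(1+\Theta)^{-A}.
\]
Likewise $|\E_{t_0}e^{i\omega\cdot\nabla\Psi(z)}|\lesssim(1+|\omega|)^{-A}$ for $\omega\in\R^3$.
\item[(b)] Suppose the time of $z_1$ is at least $t_0+T/2$ and $|\omega_1|\ge N_0$. Suppose also that either $|z_1-z_j|\ge4L$ for $2\le j\le n$, or $n=2$ and $|z_1-z_2|\ge\frac12$. Then $\E_{t_0}\exp(i\sum_j\omega_j\Psi(z_j))=\oO(\eps^\infty)$.
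\end{enumerate}
\end{cor}
\begin{proof}
In (a) we have $\|\nu\|\lesssim\Theta$, and we may assume that $\Theta$ is large. Let $\ell=\Theta^{1/7}\wedge L$, so that $\ell^7\le\Theta\le\ell^B$ with $B=7+3/\kappa$. If $|z-z'|\le\ell$, apply the lemma with $\nu_0=\nu$; evaluating on $\mathcal Q_z$ gives $\max_q|\nu(q)|\gtrsim\Theta$. Otherwise apply it at scale $\ell/4$ around the point with the larger frequency, which is at least $\Theta/3$. The gradient is treated in the same way.

The first case of (b) is the lemma with $\ell=L$. If $n=2$ and $\frac12\le|z_1-z_2|\le4L$, then (a) applies with $\Theta\gtrsim|\omega_1|$.
\end{proof}

The proof of Lemma~\ref{lem:char} also applies to $\Psi^0$, with no upper bound on $\ell$. Thus $\hat\mu$ decays faster than any power. All its derivatives are bounded, so by interpolation it is a Schwartz function.

\subsection{Wick polynomials and averaged coefficients}

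Let $\psi$ be even, with $\hat\psi$ smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $F$ be a Borel function with
\begin{equation}\label{eq:growth}
|F(x)|\le C(1+|x|)^m .
\end{equation}
All our estimates are uniform over such functions. For dyadic $N\ge1$, set $F_{\le N}=F*N\psi(N\cdot)$ and $F_N=F_{\le2N}-F_{\le N}$. Define
\[
a_k=\frac1{k!}\,\E F_{\le N_1}^{(k)}(\Psi)\quad(0\le k\le3),\qquad G_N(x)=F_{\le N}(x)-a_0-a_1x .
\]
As in \cite{SX18}, the Wick polynomials of $\Psi$ are determined by $W_0=1$, $W_k'=kW_{k-1}$ and $\E W_k(\Psi)=0$ for $k\ge1$.

\begin{lem}\label{lem:coef}
For $N\le N_1$ and all $k,A$ we have $|\E F_N^{(k)}(\Psi)|\lesssim N^{-A}$. Moreover, $k!\,a_k=\langle F\rangle^{(k)}(0)+\oO(\eps)$.
\end{lem}
\begin{proof}
Split $F$ into its parts on $|x|>N$ and on $|x|\le N$. The first contributes $\oO(N^{-A})$, because $\psi$ is Schwartz and $\Psi$ has all moments. So does the second, by Fourier inversion and Corollary~\ref{cor:char}(a) with $\omega'=0$. The same bound holds for $\Psi^0$ and all $N$.

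It remains to compare $\E f(\Psi)$ and $\E f(\Psi^0)$ for $f=F_{\le N}^{(k)}$ and $N\asymp\eps^{-1/20}$. We compare each of them with $\E f(\Psi_\Lambda)$, which is the same on the torus and on the whole space. In either case, interpolate linearly between the two kernels $g_0$ and $g_1$. Put $Z_\sigma=\int g_\sigma\zeta$ and $\bar g(y)=\int_{B(y,2)}(|g_0|+|g_1|)$. Heat kernel bounds give
\[
\int|g_1-g_0|\,\bar g\lesssim\eps,\qquad\int|g_1-g_0|\,\bar g^2\lesssim\eps^2,\qquad\|Z_1-Z_0\|_p\lesssim\eps^{1/2}.
\]
Expand $f'(Z_\sigma)$ in the contribution of $B(y,1)$, and then remove the contribution of $B(y,2)$ from the argument of $f''$. By independence,
\[
\E[\zeta(y)f'(Z_\sigma)]=\E[\zeta(y)Z_\sigma]\,\E f''(Z_\sigma)+\oO(N^6\bar g(y)^2).
\]
By the first claim, $\E f''(Z_\sigma)=\oO(1+N^6\eps^{1/2})=\oO(1)$. Integrating against $g_1-g_0$ gives $\partial_\sigma\E f(Z_\sigma)=\oO(\eps)$.
\end{proof}

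\section{Regularity structures and abstract equation}\label{sec:abstract}

In this section the variables are macroscopic. Thus $\lL$, $P$ and $K_r$ are defined with $\eps=1$, and $r\le\frac14$. A \emph{driver} $\X$ is a collection of locally bounded Borel functions $X_0,\dots,X_3,c_{10},c_{11},c_{20}$ on $\R\times\T^3$. The associated equation is
\begin{equation}\label{eq:driver}
\lL v=-\sum_{k=0}^3X_k\frac{v^k}{k!}-c_{10}-(c_{11}+c_{20})v .
\end{equation}
For $ij\in\{10,11,20\}$, set
\[
X_{ij}^r=X_i\,(K_r*X_j)-c_{ij},\qquad\alpha_k=\tfrac12(k-3),\qquad\alpha_{ij}=\alpha_i+\alpha_j+2 .
\]
For $\varphi$ supported in $B(0,1)$, let $\varphi_z^r$ be its parabolic rescaling to $B(z,r)$ with the same integral. Fix $\delta=1/100$ and a large integer $k_0$. The \emph{norm} of $\X$ on a compact set is the least $C$ such that
\[
|X_k(\varphi_z^r)|\le Cr^{\alpha_k-\delta},\qquad|X_{ij}^r(\varphi_z^r)|\le Cr^{\alpha_{ij}-\delta}
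\]
for $z$ in that set, all $r$, and $\|\varphi\|_{\cC^{k_0}}\le1$. A sequence of drivers \emph{converges} if its norms are bounded on compact sets and the seven functions $X_k$, $X_{ij}^{1/4}$ converge as distributions.

\begin{prop}\label{pr:abstract}
Let $\eta\in(-\frac35,-\frac12)$. Let $\X^n$ be convergent drivers, and let $v^n$ solve \eqref{eq:driver} with continuous initial data converging in $\cC^\eta$. There are $T_*\in(0,\infty]$ and $v\in\cC([0,T_*),\cC^\eta)$, depending only on the limits, such that for every $T_0<T_*$,
\[
v^n\to v\ \text{ in }\cC([0,T_0],\cC^\eta),\qquad\limsup_n\,\sup_{0<t\le T_0}t^{-\eta/2}\|v^n(t)\|_\infty<\infty .
\]
If $T_*$ is finite, then $v$ is unbounded in $\cC^\eta$ near $T_*$.
\end{prop}
\begin{proof}
Take symbols $\Xi_k$ of homogeneity $\alpha_k-2\delta$, and let $\gamma=1+3\delta$. In the notation of \cite{Hai14}, consider the fixed point problem
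\begin{equation}\label{eq:fixed}
\mathcal V=Pv(0)-\mathcal P\1_+\sum_k\Xi_k\mathcal V^k/k!\qquad\text{in }\dD^{\gamma,\eta}.
\end{equation}
The symbols of homogeneity below $\delta$ in the sum are the $\Xi_k$, the products of $\Xi_1$ with the spatial monomials of degree one, and the three symbols $\Xi_i\iI(\Xi_j)$.

Let $\bar K$ be the truncated kernel of \cite[Section 5]{Hai14}, which differs from $K_{1/4}$ by a test function. To a driver we associate the canonical model with $\Pi_z\Xi_k=X_k$, modified by
\[
\Pi_z\big(\Xi_i\iI(\Xi_j)\big)=X_i\big(\bar K*X_j-(\bar K*X_j)(z)\big)-c_{ij}.
\]
A change of base point adds only a multiple of $\Xi_i$ to these three symbols, and they occur in no other symbol. The algebraic identities are therefore preserved. With $q=(\bar K-K_r)*X_j$, the right hand side equals
\[
X_{ij}^r-X_i\cdot(K_r*X_j)(z)+X_i\cdot(q-q(z)).
\]
Put $\varsigma=\alpha_j+2-\delta\in(0,1)$. Summing over dyadic pieces of the kernel gives $|K_r*X_j|\lesssim r^\varsigma$ and $|D^kq|\lesssim r^{\varsigma-|k|}$ for $k\ne0$. So bounded drivers give models satisfying the analytic bounds with $\delta$ to spare in the exponents. At each fixed scale, convergence as distributions is locally uniform in the base point. Hence convergent drivers give convergent models.

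By \cite[Proposition 6.12]{Hai14}, the sum in \eqref{eq:fixed} is strongly locally Lipschitz from $\dD^{\gamma,\eta}$ to $\dD^{\delta,3\eta-2\delta}$, with values in a sector of regularity $-\frac32-2\delta$. Both of the last two exponents exceed $-2$. Under these conditions, \cite[Theorem 7.8, Proposition 7.11, Corollary 7.12]{Hai14} give a unique solution up to blow-up in $\cC^\eta$, depending continuously on the model and the initial data.

Finally, for the model of a driver, reconstruction is given almost everywhere by $(\Pi_zf(z))(z)$. We have $\mathcal V=v\1-\iI(\Xi_0)-v\iI(\Xi_1)$ up to monomials of degree one. Substituting this into \eqref{eq:fixed} shows that $v$ solves \eqref{eq:driver}. Solutions of \eqref{eq:driver} with $|v|\lesssim t^{\eta/2}$ are unique by Gronwall's inequality.
\end{proof}

We use the same notation for drivers in microscopic variables. Their rescaled versions are obtained by evaluating at $(t/\eps^2,x/\eps)$ and multiplying $X_k$ by $\eps^{\alpha_k}$ and $c_{ij}$ by $\eps^{\alpha_{ij}}$. Equation \eqref{eq:driver} is then the rescaled form of
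\begin{equation}\label{eq:microdriver}
-\eps^{-1}\lL v=\sum_kX_k\frac{v^k}{k!}+\eps c_{10}+\eps(c_{11}+c_{20})v .
\end{equation}

\section{Bounds on the renormalised models}\label{sec:bounds}

\subsection{A multiscale inequality}

For a random field $X$, write $X=\oO_r(A)$ if for every $p$ there is $k$ such that $\|X(\varphi_z^r)\|_p\lesssim A\|\varphi\|_{\cC^k}$, uniformly in $z$ and $\varphi$. Write $\tO_r(A)$ if this holds with $\la$. Call a field $q$ \emph{$r$-smooth of size $B$} if $\|D^kq(z)\|_p\lesssim Br^{-|k|}$ for all $k,p$. Suppose that $X=\oO_s(A)$ and $r\ge s$. We use the following facts.
\begin{enumerate}
\item[(O1)] $X=\oO_r(A)$.
\item[(O2)] If $q$ is $s$-smooth of size $B$, then $qX=\oO_s(AB)$.
\item[(O3)] If $s\ge2$, then $J_s*X$ is $s$-smooth of size $s^2A$.
\item[(O4)] If $s\ge1$ and $X(z)$ depends only on the noise in $B(z,Cs)$, then $X-\E X=\oO_r((s/r)^{5/2}A)$.
\item[(O5)] For $k$ large, the supremum of $|X(\varphi_z^s)|$ over $\|\varphi\|_{\cC^k}\le1$ and over $z$ in a ball of radius $r$ has $L^p$ norm $\lesssim(r/s)^{5/p}A$.
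\end{enumerate}
Here (O3) is immediate, and (O1) follows from a partition of unity at scale $s$. The same partition and the Marcinkiewicz--Zygmund inequality give (O4). For (O2) and (O5), expand the test function, multiplied by $q$ in the first case, in a Fourier series on a ball of radius comparable to $s$. Then use H\"older's inequality for (O2), and a covering by $\oO((r/s)^5)$ balls for (O5). Facts (O2) and (O3) are local: they use only bounds within distance $Cs$ of the point considered.

\begin{lem}\label{lem:multi}
Let $0<\gamma<\frac52$, $1\le s_0\le r$ and $X=\oO_{s_0}(A)$. Suppose that for $s_0\le s\le r$ there is a field $X^{(s)}$, depending only on the noise within distance $Cs$, such that $X-X^{(s)}=\oO_s(A(s_0/s)^\gamma)$. Then $X-\E X=\oO_r(A(s_0/r)^\gamma)$.
\end{lem}
\begin{proof}
Write $X=X^{(s_0)}+\sum_{s_0\le s<r}(X^{(2s)}-X^{(s)})+(X-X^{(r)})$ and centre each term. By (O1) and (O4), the total is $\oO_r(A\sum_s(s/r)^{5/2}(s_0/s)^\gamma)$. This sum is dominated by its term $s=r$.
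\end{proof}

\begin{cor}\label{cor:multi}
Let $H$ and $H'$ be maps on fields that commute with translations, and whose values at $z$ depend only on the field in $B(z,Cs_0)$. Suppose that $H[\Psi]=\oO_{s_0}(A)$, that $H'[\Psi]=\oO_{s_0}(As_0^{1/2})$, and that for $s\ge s_0$,
\[
H[\Psi_s]-H[\Psi]+\Psi_{>s}H'[\Psi]=\oO_{s_0}(As_0/s),\qquad H'[\Psi_s]-H'[\Psi]=\oO_{s_0}(As_0s^{-1/2}).
\]
Then for $r\ge s_0$, omitting the argument $\Psi$,
\[
H'-\E H'=\oO_r(As_0r^{-1/2}),\qquad H-\E H-(\E H')\Psi=\oO_r(As_0/r).
\]
\end{cor}
\begin{proof}
The first bound is Lemma~\ref{lem:multi} with $\gamma=\frac12$. For the second, take $X=H[\Psi]-(\E H')\Psi$ and $X^{(s)}=H[\Psi_s]-(\E H')\Psi_s$. By the first bound, \eqref{eq:psi} and (O2),
\[
X-X^{(s)}=\Psi_{>s}(H'-\E H')+\oO_s(As_0/s)=\oO_s(As_0/s).
\]
Apply the lemma with $\gamma=1$.
\end{proof}

\subsection{First order bounds}

Let $0\le n\le4$. Say that $f$ has \emph{rank $n$ and size $A$ up to scale $r$} if
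\[
|f^{(j)}(x)|\le A(1+|x|)^m\quad(j\le n+3),\qquad|\E f^{(j)}(\Psi)|\le Ar^{(j-n)/2}\quad(j<n).
\]
For $n\ge1$, the derivative $f'$ then has rank $n-1$.

\begin{prop}\label{pr:first}
If $f$ has rank $n$ and size $1$ up to scale $r\ge1$, then $f(\Psi)=\oO_r(r^{-n/2})$.
\end{prop}
\begin{proof}
We use induction on $n$, the case $n=0$ being clear. For $1\le s\le r$, Taylor's formula gives
\[
f(\Psi_s)-f(\Psi)=\sum_{1\le j<n}f^{(j)}(\Psi)\frac{(-\Psi_{>s})^j}{j!}
\]
up to a remainder with $L^p$ norms $\oO(s^{-n/2})$. Each term of the sum is $\oO_s(s^{-n/2})$, by induction, \eqref{eq:psi} and (O2). Apply Lemma~\ref{lem:multi} with $s_0=1$ and $\gamma=n/2$.
\end{proof}

\subsection{Second order bounds}

\begin{prop}\label{pr:second}
Let $f,g$ have ranks $n,n'\ge1$ and size $1$ up to scale $s_0\ge1$. Set $A=s_0^{2-(n+n')/2}$ and
\[
H=f(\Psi)\,J_{s_0}*g(\Psi),\qquad H'=f'(\Psi)\,J_{s_0}*g(\Psi)+f(\Psi)\,J_{s_0}*g'(\Psi).
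\]
Then $|\E H|\lesssim A$ and $|\E H'|\lesssim As_0^{1/2}$. For $r\ge s_0$,
\[
H-\E H=\oO_r(A(s_0/r)^{1/2}),\qquad H-\E H-(\E H')\Psi=\oO_r(As_0/r).
\]
\end{prop}
\begin{proof}
Since $\Psi=\oO_r(r^{-1/2})$, it suffices to check the hypotheses of Corollary~\ref{cor:multi}. For $s_0=1$ they hold pointwise in $L^p$. Let $s_0\ge2$. The bounds on $H$ and $H'$ follow from Proposition~\ref{pr:first}, (O2) and (O3). With $q=-\Psi_{>s}$, Taylor's formula with remainder of order $n\vee2$ gives, as above,
\begin{align*}
f(\Psi_s)-f(\Psi)&=\oO_{s_0}\big(s_0^{-n/2}(s_0/s)^{1/2}\big),\\
f(\Psi_s)-f(\Psi)-qf'(\Psi)&=\oO_{s_0}\big(s_0^{-n/2}s_0/s\big).
\end{align*}
The same holds for $g$, $f'$ and $g'$ with their respective ranks. On $B(z,Cs_0)$, the field $q-q(z)$ is $s_0$-smooth of size $s_0s^{-3/2}$. Hence $J_{s_0}*(qg'(\Psi))-q\,J_{s_0}*g'(\Psi)$ is $s_0$-smooth of size $s_0^{2-n'/2}(s_0/s)^{3/2}$. Multiplying these expansions by means of (O2) and (O3) gives the remaining hypotheses.
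\end{proof}

Define
\[
\Gamma(f,g)=\E[f(\Psi)\,K_\Lambda*g(\Psi)],\quad\Gamma_0(f)=\Gamma(f',f),\quad\Gamma_1(f)=\Gamma(f',f')+\Gamma(f'',f).
\]
Let $\X(f)$ be the driver with
\[
X_k=f^{(k)}(\Psi),\quad c_{10}=\Gamma_0(f)+\Gamma_1(f)\Psi,\quad c_{11}=\Gamma(f',f'),\quad c_{20}=\Gamma(f'',f).
\]
Its second order objects have one of the two forms
\[
Z^r=f(\Psi)\,K_r*g(\Psi)-\Gamma(f,g),\qquad\widehat Z^r=Z^r-\big(\Gamma(f',g)+\Gamma(f,g')\big)\Psi .
\]
Suppose that $f,g$ have ranks $n,n'$ and size $1$ up to scale $\Lambda$, and let $r\ge1$. We sum Proposition~\ref{pr:second} over $s_0$, using the fluctuation bounds for $s_0\le r$ and the bounds on the means for $s_0>r$. This gives
\begin{equation}\label{eq:second}
\begin{aligned}
n+n'=4:&\quad Z^r=\oO_r(\log(2\Lambda/r)),\\
n+n'=5:&\quad Z^r=\oO_r(r^{-1/2}\log2r),\qquad\widehat Z^r=\oO_r(r^{-1/2}\log(2\Lambda/r)),\\
n+n'=6:&\quad\widehat Z^r=\oO_r(r^{-1}\log2r).
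\end{aligned}
\end{equation}

\begin{prop}\label{pr:cubic}
The rescaled drivers $\X(W_3)$ have norms bounded in probability. Their seven distributions converge in law, jointly with the rescaled $\Psi$, to a limit that does not depend on the noise.
\end{prop}
\begin{proof}
The bound on the norms follows from (O5), together with Proposition~\ref{pr:first} and \eqref{eq:second} for $r\ge1$, and pointwise moment bounds for $r<1$.

Let $W_{k,s_0}$ be the Wick polynomials of $\Psi_{>s_0}$, and put $D_k=W_k(\Psi)-W_{k,s_0}(\Psi_{>s_0})$ for $k\le3$. Then $D_0=0$, $\E D_k=0$ and $D_k=\oO_{s_0}(s_0^{-k/2})$. For $s\ge s_0$, subtracting $\Psi_{>s}$ from both arguments gives a field that depends only on the noise within distance $s$, namely $\sum_j\binom kjD_j(-\Psi_{>s})^{k-j}$. Induction on $k$ and Lemma~\ref{lem:multi} with $\gamma=(k+1)/2$ therefore give
\[
D_k=\oO_\Lambda\big((s_0/\Lambda)^{1/2}\Lambda^{-k/2}\big).
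\]
Keep $s_0/\Lambda$ fixed and let $\eps\to0$. By the central limit theorem for finite range fields and \eqref{eq:psi}, the rescaled $\Psi_{>s_0}$ converges in law as a smooth field, with all its moments, to a Gaussian field that does not depend on $\zeta$. Letting $s_0/\Lambda\to0$ proves the claim for the $X_k$.

By Proposition~\ref{pr:second}, the kernels $J_s$ with $s\le s_0$ contribute $\oO_{1/4}((s_0/\Lambda)^{1/2})$ to the rescaled $X_{ij}^{1/4}$. The contribution of the other kernels is a continuous function of the $X_k$, minus counterterms whose coefficients converge by uniform integrability. We conclude by again letting $s_0/\Lambda\to0$.
\end{proof}

Call a family of fields $Z^r$ \emph{negligible of order $\alpha\le0$} if
\[
\|Z^r(z)\|_p\la1\quad(r\le1),\qquad Z^r=\tO_r(r^{\alpha-1/28})\quad(1\le r\le\Lambda).
\]
Then $\eps^\alpha Z^r=\tO_r(\eps^{\delta/2}(\eps r)^{\alpha-\delta/2})$ for all $r\le\Lambda$. Call two drivers \emph{close} if the differences of their $X_k$ and of their $X_{ij}^r$ are negligible of orders $\alpha_k$ and $\alpha_{ij}$. If $\kappa$ is small, (O5) shows that these differences, rescaled, tend to zero in probability in the norms of Section~\ref{sec:abstract}.

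\begin{prop}\label{pr:low}
If $a_2=\oO(\eps)$, then $\X(G_{N_0})$ is close to $\X(a_3W_3)$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:coef}, $G_{N_0}-a_3W_3$ has rank $4$ and size $\tO(1)$ up to scale $\Lambda$. Apply Proposition~\ref{pr:first}, and apply \eqref{eq:second} using bilinearity.
\end{proof}

\subsection{Values of renormalisation constants}

For a Borel function $F$ satisfying \eqref{eq:growth}, we set $\Gamma_j=\Gamma_j(G_{N_1})$.

\begin{prop}\label{pr:constants}
If $a_2=\oO(\eps)$, then $\Gamma_0=\oO(1)$ and $\Gamma_1=\frac{3a_3^2}{32\pi^2}|\log\eps|+\oO(1)$.
\end{prop}
\begin{proof}
Let $\gamma_N(z,a)=\E[G_N'(\Psi(z)+a)G_N(\Psi(0)+a)]$, so that $\Gamma_j(G_N)=\int K_\Lambda(z)\,\partial_a^j\gamma_N(z,0)\,dz$. We claim that for $N<N_1$, $j\le1$ and all $c,A>0$,
\begin{equation}\label{eq:gammaN}
|\partial_a^j(\gamma_{2N}-\gamma_N)(z,0)|\lesssim N^{1+c}\,\1_{|z|_e\le N^{c-1}}+N^{-A}.
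\end{equation}
Let $c'=c/(2m+1)$. Cutting off $F-a_0-a_1x$ at $|x|=N^{c'}$ costs $\oO(N^{-A})$. After this, $\gamma_{2N}-\gamma_N=\E B(\Psi(z)+a,\Psi(0)+a)$ with $|B|\lesssim N^{1+2mc'}$. The Fourier transform of $B$ is polynomially bounded in $N$, and is supported where $N\le|\omega|\vee|\omega'|\le4N$. Corollary~\ref{cor:char}(a) gives the claim if $|z|_e>N^{c-1}$. It also allows us to multiply $\hat B$ by $\hat\psi((\omega+\omega')/N^{c'})$ at a cost $\oO(N^{-A})$. The derivative in $a$ then costs only $N^{c'}$, which proves \eqref{eq:gammaN}.

Write $K_\Lambda=\sum_sJ_s$. Since $\int_{|z|_e\le d}P\lesssim d^2$, \eqref{eq:gammaN} shows that $J_1$ contributes $\oO(1)$ to $\Gamma_j$. In the contribution of $J_s$ with $s\ge2$, it allows us to replace $G_{N_1}$ by $G_N$ with $N\asymp s^{1/100}$, at a cost $\oO(1/s)$. By Lemma~\ref{lem:coef}, $G_N-a_3W_3$ has rank $4$ and size $\oO(N^7)$ up to scale $s$. By Proposition~\ref{pr:second}, $J_s$ thus contributes $\oO(N^{14}s^{-1/2})$ to both $\Gamma_0$ and $\Gamma_1-a_3^2\Gamma_1(W_3)$. This is summable in $s$.

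It remains to compute $\Gamma_1(W_3)$. Let $C(z)=\E\Psi(z)\Psi(0)$. By finite range of dependence, the fourth cumulants involving both $\Psi(z)$ and $\Psi(0)$ are $\oO((1+|z|)^{-3})$. Hence $\Gamma_1(W_3)=18\int K_\Lambda C^2+\oO(1)$. Let $P^0$ be the heat kernel and $C^0(t,x)=\frac12\int_{|t|}^\infty P^0(t',x)\,dt'$. For $1\le|z|\le\Lambda$ we have $C=C^0+\oO(\eps+|z|^{-2})$ and $P=P^0+\oO(\eps^2|z|^{-1})$. Moreover
\[
\int_0^\infty P^0(C^0)^2\,dt=\tfrac23C^0(0,x)^3=\tfrac23(8\pi|x|_e)^{-3}.
\]
Integrating over $1\le|x|_e\le\Lambda$ gives $\Gamma_1(W_3)=\frac3{32\pi^2}\log\Lambda+\oO(1)$.
\end{proof}

\section{Bounds for the high frequencies of the force}\label{sec:high}

\subsection{Decomposition of the solution}

In this section, $F$ satisfies \eqref{eq:growth} and $a_2=\oO(\eps)$, and $u$ is a solution of
\begin{equation}\label{eq:general}
\lL u=-\eps F(u)+\zeta .
\end{equation}
Let $\tau$ be the first time $t$ at which one of the following occurs:
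\[
t=T_0/\eps^2,\qquad\|\Psi(t)\|_\infty\ge L,\qquad\|(u-\Psi)(t)\|_\infty\ge L^2(1+t)^{-1/4}.
\]
We replace $F$ by $F\1_{[-L^3,L^3]}$. This does not change the equation before $\tau$, and it changes $a_k$ and $\Gamma_j$ by $\oO(\eps^\infty)$. From now on, therefore, $|F|\la1$ and $|\hat F|\la1$. We abbreviate
\[
F^\flat=F_{\le N_0},\quad F^\natural=F_{\le N_1},\quad R=F-F^\flat,\quad R^\natural=F^\natural-F^\flat,\quad G=G_{N_0}.
\]

Let $v$ solve $\lL v=-\eps F(u)\1_{(0,\tau)}$ with $v(0)=(u-\Psi)(0)$. Then $U=\Psi+v$ equals $u$ before $\tau$. With $Q=P\1_{t\le2T}$, define
\[
w=-\eps\,Q*(F(u)\1_{(0,\tau)}),\qquad\phi=v-w,\qquad Y=\Psi+\phi ,
\]
so that $U=Y+w$. For $t\ge2T$ we have $\phi(t)=e^{2T(\Delta-\eps^2)}v(t-2T)$, which is $\fF_{t-2T}$-measurable. Under $\E_{t-T}$, Corollary~\ref{cor:char} thus applies to $Y$ in place of $\Psi$ at times in $[2T,t+T]$. Since $|\lL w|\la\eps$, we also have, for unit balls $B$ and $q<\infty$,
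\begin{equation}\label{eq:w}
|w|+|\nabla w|+\|\partial_tw\|_{L^q(B)}+\|\nabla^2w\|_{L^q(B)}\la\eps .
\end{equation}

Let $\Omega_0$ be the event that $\|\nabla^2\Psi\|_{L^{1/\kappa}(B)}\le L$ for all unit balls centred at times in $[0,2T_0/\eps^2]$. Its complement has probability $\oO(\eps^\infty)$. Let $Z$ be a random variable attached to a point $z=(t,x)$ with $5T\le t\le T_0/\eps^2+T$. We write $Z\preceq_pA$ if, on $\Omega_0\cap\{\tau>0\}$, $|Z|$ is bounded by an $\fF_{t+CT}$-measurable variable $\eE$ with $(\E_{t-CT}\eE^p)^{1/p}\la A$ almost surely. Below, $\chi$ denotes a smooth cutoff on a ball of bounded radius around $z$, and $\|\cdot\|_{\pm1}$ is the norm of $L^2_tH_x^{\pm1}$.

\subsection{A weak Taylor formula}

The first lemma says that a high frequency function of $Y$ oscillates in space-time. For Fourier variables $(\sigma,k)\in\R\times\R^3$ and $\varkappa\ge1$, set
\[
\Upsilon_\varkappa(\sigma,k)=1+\frac{|\sigma|}\varkappa+\min\Big(\frac{|k|^2}\varkappa,\frac{|k|^3}{\varkappa^3}\Big).
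\]

\begin{lem}\label{lem:spectral}
Let $t\ge5T$, $N_0\le N\le N_2$ and $1\le\varkappa\le N$. Let $Z$ be either $\chi F_N(Y+a)$ with $a\in\R$, or $N^{-1}\chi F_N'(Y)$. Almost surely,
\[
\big(\E_{t-T}\|\hat Z/\Upsilon_\varkappa\|_{L^2}^2\big)^{1/2}\la\varkappa N^{-7/4}+\varkappa^2N^{-2},\qquad\big(\E_{t-T}\|Z\|_{-1}^2\big)^{1/2}\la N^{-1}.
\]
\end{lem}
\begin{proof}
We have $|Z|\la1$. By Fourier inversion and Corollary~\ref{cor:char}(a), $\E_{t-T}Z(y)Z(y')=\oO(\eps^\infty)$ whenever $|y-y'|_e\ge L/N$. Integrating over all pairs of points, and then over pairs with equal times, we obtain
\[
\E_{t-T}|\hat Z(\sigma,k)|^2\la N^{-4},\qquad\int\E_{t-T}|\hat Z(\sigma,k)|^2\,d\sigma\la N^{-3}.
\]
Use the first bound for $|\sigma|\le N$ and the second for $|\sigma|>N$. As $\Upsilon_\varkappa$ increases with $|\sigma|$,
\begin{align*}
\E_{t-T}\|\hat Z/\Upsilon_\varkappa\|_{L^2}^2&\la N^{-4}\int_0^N\!\!\int\Upsilon_\varkappa^{-2}\,dk\,d\sigma\\
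&\lesssim N^{-4}\int_0^N\Big(\frac{\varkappa^{3/2}}{(1+\sigma/\varkappa)^{1/2}}+\frac{\varkappa^3}{1+\sigma/\varkappa}\Big)d\sigma\la N^{-4}(\varkappa^2N^{1/2}+\varkappa^4).
\end{align*}
For $\|Z\|_{-1}$, use the second bound when $|k|\le N$ and Plancherel's theorem when $|k|>N$.
\end{proof}

The second lemma applies to the solution itself. It uses the fact that $\nabla U$ is rarely small.

\begin{lem}\label{lem:parts}
For $N_0\le N\le N_2$, one can write $(F-F_{\le N})(U)=f_0+\operatorname{div}f_1$, where on balls $B$ of bounded radius around $z$,
\[
\|f_i\|_{L^1(B)}\preceq_1N^{-1},\qquad\|f_i\|_{L^2(B)}\preceq_2N^{-3/4}.
\]
\end{lem}
\begin{proof}
The function $f=F-F_{\le N}$ has a primitive $\bar f$ with $|\bar f|\la1/N$. Indeed, $\bar f$ is the convolution of $F$ with $\1_{x>0}-\int_{-\infty}^{Nx}\psi$. Set $j=(1+N|\nabla U|^2)^{-1}$ and $\mathbf n=Nj\nabla U$, so that $\mathbf n\cdot\nabla U=1-j$. By the chain rule for Lipschitz functions of Sobolev functions,
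\[
f(U)=\big(jf(U)-\bar f(U)\operatorname{div}\mathbf n\big)+\operatorname{div}\big(\bar f(U)\mathbf n\big).
\]
This defines $f_0$ and $f_1$, and $|f_0|+|f_1|\la(j+1/N)(1+|\nabla^2U|)$.

By \eqref{eq:w}, $N|\nabla w|^2\le1$, so $j\lesssim j_0:=(1+N|\nabla Y|^2)^{-1}$. Esseen's inequality bounds the probability that a random vector in $\R^3$ lies in a given ball of radius $d$ by $Cd^3$ times the integral of the modulus of its characteristic function over $|\omega|\le1/d$. By Corollary~\ref{cor:char}(a), the conditional probability that $|\nabla Y|\le d$ is thus $\oO(d^3)$ for $d\ge\eps$. Summing over dyadic $d\ge N^{-1/2}$ gives
\[
\E_{t-T}\,j_0\lesssim N^{-1},\qquad\E_{t-T}\,j_0^2\lesssim N^{-3/2}.
\]
On $\Omega_0\cap\{\tau>0\}$ we have $|v|\la1$, and hence $\|\nabla^2U\|_{L^{1/\kappa}(B)}\la1$. Since $j_0\le1$, H\"older's inequality bounds $\|j_0(1+|\nabla^2U|)\|_{L^p(B)}$ by $\tO((\int_Bj_0^p)^{1/p-\kappa})$. Jensen's inequality finishes the proof.
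\end{proof}

Define
\[
M=(F_{\le1/\eps}-F^\flat)(Y)\,\1_{t\ge5T}.
\]

\begin{prop}\label{pr:taylor}
Let $t\ge10T$ and $\varphi=\rho(z-\cdot)$. Then
\begin{align}
\1_{t<\tau}\int\varphi\,\big[R(U)-M+\eps(R^\natural)'(Y)\,Q*F^\natural(Y)\big]&\preceq_1\eps^{3/2+1/28},\label{eq:taylor1}\\
\big\|\chi\,K_1*(R(U)-R^\natural(Y))\big\|_{L^2}&\preceq_2\eps^{1/2+1/28}.\label{eq:taylor2}
\end{align}
\end{prop}
\begin{proof}
We first prove that
\begin{equation}\label{eq:taylor0}
\int\varphi\,\big[R(U)-M-(R^\natural)'(Y)w\big]\preceq_1\eps^{3/2+1/28}.
\end{equation}
By Lemma~\ref{lem:parts}, $F-F_{\le N_2}$ contributes $\preceq_1\eps^{5/3}$. There remain $\oO(|\log\eps|)$ dyadic pieces $F_N$. With $S=4\psi(4\cdot)$ we have $F_N=F_N*NS(N\cdot)$, and so
\begin{equation}\label{eq:sampling}
F_N(Y+w)=\int F_N(Y+a/N)\,S(Nw-a)\,da .
\end{equation}
This identity moves the dependence on $w$ into the test function.

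Suppose that $1/\eps\le N<N_2$. Put $\varkappa=N\eps$ and $y_a=\varphi S(Nw-a)$. Write $\Delta y_a=y_a'+y_a''$ with $y_a''=N^2|\nabla w|^2\varphi S''(Nw-a)$. By \eqref{eq:w},
\[
|y_a|+\frac{|\partial_ty_a|+|y_a'|}\varkappa+\frac{|\nabla y_a''|}{\varkappa^3}\la\frac{1+\eps^{-1}|\partial_tw|+\eps^{-1}|\nabla^2w|}{(1+|Nw-a|)^2}.
\]
The $L^2$ norm of the left hand side controls $\|\Upsilon_\varkappa\hat y_a\|_{L^2}$. Since $|Nw|\la\varkappa$, it follows that $\int(1+|a|/\varkappa)^2\|\Upsilon_\varkappa\hat y_a\|_{L^2}^2\,da\la1$. Let $Z_a=\chi F_N(Y+a/N)$, with $\chi=1$ on the support of $\varphi$. By \eqref{eq:sampling}, the Cauchy--Schwarz inequality and Lemma~\ref{lem:spectral},
\[
\Big|\int\varphi F_N(U)\Big|\la\Big(\int\frac{\|\hat Z_a/\Upsilon_\varkappa\|_{L^2}^2}{(1+|a|/\varkappa)^2}\,da\Big)^{1/2}\preceq_2\eps^{3/2}N^{-1/4}+\eps^{5/2}N^{1/2}\lesssim\eps^{5/3}.
\]

Suppose next that $N_0\le N<1/\eps$. Now take $y_a=\varphi\,[S(Nw-a)-S(-a)-NwS'(-a)]$. Since $\Upsilon_1\le1+|\sigma|+|k|^2$, \eqref{eq:w} gives $\|\Upsilon_1\hat y_a\|_{L^2}\la(N\eps)^2(1+|a|)^{-2}$. Hence
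\[
\int\varphi\,[F_N(U)-F_N(Y)-F_N'(Y)w]\preceq_2(N\eps)^2N^{-7/4}\le\eps^{7/4}.
\]
In the same way, $\int\varphi F_N'(Y)w\preceq_2\eps N^{-3/4}$. For $N\ge N_1$ this is at most $\eps^{3/2+1/28}$. Summing over $N$ proves \eqref{eq:taylor0}.

Next, let $D=F(U)-F^\natural(Y)$. Then
\[
D=(F-F^\natural)(U)+(F^\natural)'(Y)w+\tO(N_1^2\eps^2).
\]
By Lemma~\ref{lem:spectral}, both $\|\chi(R^\natural)'(Y)\|_{-1}$ and $\|\chi(F^\natural)'(Y)\|_{-1}$ are $\preceq_21$. Together with Lemma~\ref{lem:parts} and \eqref{eq:w}, this gives
\[
\|\chi D\|_{-1}\preceq_2N_1^{-3/4}+\eps+N_1^2\eps^2\lesssim\eps^{1/2+1/28}.
\]
Convolution with $Q$ or $K_1$ maps $L^2_tH^{-1}_x$ to $L^2_tH^1_x$ with norm $\oO(T)$. Away from the origin these kernels are smooth in space, with Gaussian decay beyond distance $L$. A partition of unity at unit scale therefore gives
\[
\|\chi\,Q*D\|_{+1}+\|\chi\,K_1*D\|_{+1}\preceq_2\eps^{1/2+1/28}.
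\]
This proves \eqref{eq:taylor2}, since $R(U)-R^\natural(Y)=D+\tO(\eps)$.

If $t<\tau$, then $w+\eps Q*F^\natural(Y)=-\eps Q*D$ on the support of $\varphi$. The integrals in \eqref{eq:taylor0} and \eqref{eq:taylor1} thus differ by at most
\[
C\eps\,\|\chi(R^\natural)'(Y)\|_{-1}\|\chi\,Q*D\|_{+1}\preceq_1\eps^{3/2+1/28}.\qedhere
\]
\end{proof}

\subsection{The terms of order $\eps$}

Proposition~\ref{pr:taylor} will produce a term $-\eps h$ in the force, where
\[
h=\rho*\big[(R^\natural)'(Y)\,Q*F^\natural(Y)\big]+(F^\flat)'(Y)\,K_1*R^\natural(Y).
\]
We split $h$ into a smooth functional of $Y$ and a conditionally centred field. Let $B^1=(R^\natural)'\otimes F^\natural$ and $B^2=(F^\flat)'\otimes R^\natural$. For $0<d\le2$, define $B_d^i$ by multiplying $\hat B^i(\omega,\omega')$ by $\hat\psi((\omega+\omega')/L)\,\hat\psi(d\omega'/L)$. For a field $Z$, set
\[
I^i[Z](z)=\int K_1(z-y)\,B^i_{|z-y|_e}(Z(z),Z(y))\,dy,\qquad H[Z]=\rho*I^1[Z]+I^2[Z],
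\]
and $H'[Z]=\partial_aH[Z+a]|_{a=0}$.

Each $B^i$ is the derivative in the first variable of a function bounded by $\tO(1)$, and $|\omega|\lesssim L/d$ on the support of the multiplier. Hence $|B_d^i|\la1/d$. The function $(x,x')\mapsto B_d^i(x,x+dx')$ has frequencies at most $2L$, so its derivatives up to order two are also $\tO(1/d)$. Since $\int|K_1(z)|\,|z|_e^{-1}dz\lesssim1$, we obtain $|H|+|H'|\la1$ and
\begin{equation}\label{eq:H}
\begin{aligned}
|H[Z+q]-H[Z]-qH'[Z]|(z)&\la|q(z)|^2+\operatorname{Lip}q,\\
|H'[Z+q]-H'[Z]|(z)&\la|q(z)|+\operatorname{Lip}q .
\end{aligned}
\end{equation}
Here $\operatorname{Lip}q$ is the Euclidean Lipschitz constant of $q$ on $B(z,2)$. Let $\tilde h=(h-H[Y])\1_{t\ge10T}$.

\begin{lem}\label{lem:h}
Let $d_j=\Gamma_j-\Gamma_j(G)$. For $1\le r\le\Lambda$,
\begin{gather}
H[\Psi]-d_0-d_1\Psi=\tO_r(r^{-1}),\qquad H'[\Psi]-d_1=\tO_r(r^{-1/2}),\label{eq:Hbound}\\
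\eps\tilde h=\tO_r(\eps r^{-1}+\eps^{2/7}r^{-2}),\qquad|\eps\tilde h|=\tO_r(r^{-1}).\label{eq:hbound}
\end{gather}
\end{lem}
\begin{proof}
By \eqref{eq:H} and \eqref{eq:psi}, Corollary~\ref{cor:multi} applies to $H,H'$ with $s_0=1$ and $A=\tO(1)$. To identify the means, note that $G_{N_1}=G+R^\natural$. Thus
\[
d_j=\partial_a^j\big|_{a=0}\int K_\Lambda(z)\,\E\big((R^\natural)'\otimes G_{N_1}+G'\otimes R^\natural\big)(\Psi(z)+a,\Psi(0)+a)\,dz .
\]
The frequencies of $R^\natural$ are at least $N_0$. By Corollary~\ref{cor:char}, each of the following changes therefore costs $\oO(\eps^\infty)$.
\begin{itemize}
\item Add back $a_0+a_1x$ to $G_{N_1}$ and $G$, so that the integrand involves $B^1+B^2$. For the linear term, approximate $x$ by $\eps^{-A}\sin(\eps^Ax)$ with $A$ large.
\item Replace $K_\Lambda$ by $K_1$. The two kernels agree on $|z|\le\frac12$.
\item Replace $B^i$ by $B^i_{|z|_e}$. The difference has $\Theta\gtrsim L$ on its Fourier support.
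\end{itemize}
As $\int\rho=1+\oO(\eps^2)$, we get $\E H[\Psi]=d_0+\tO(\eps^2)$ and $\E H'[\Psi]=d_1+\tO(\eps^2)$. This proves \eqref{eq:Hbound}.

The conditional versions of the last two changes, with $Q$ in place of $K_\Lambda$, give $\E_{t-T}\tilde h(z)=\oO(\eps^\infty)$. Both $Q*F^\natural(Y)$ and its gradient are $\tO(1)$, so Lemma~\ref{lem:spectral} gives $\E_{t-T}\tilde h(z)^2\la1$. Finally, $|\tilde h|\la N_1$. Apply Lemma~\ref{lem:mart}, with $S=T$ and $p\ge1/\kappa$, to spatial averages of $\tilde h$ and of $|\tilde h|$. This gives \eqref{eq:hbound}.
\end{proof}

\subsection{The driver of the solution}

Set $\tilde v=v+\eps K_1*(R(u)\1_{(0,\tau)})$, so that $|\tilde v-v|\la\eps$ and $\tilde v(0)=v(0)$. On $(0,\tau)$,
\begin{equation}\label{eq:tildev}
-\eps^{-1}\lL\tilde v=F^\flat(u)+\rho*(R(u)\1_{(0,\tau)}).
\end{equation}
Define a driver $\X$ by
\begin{gather*}
X_0=G(\Psi)+\rho*M-\eps\tilde h+e,\qquad X_k=G^{(k)}(\Psi)\quad(k\ge1),\\
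c_{10}=\eps^{-1}(a_0+a_1\Psi)-H[\Psi],\qquad c_{20}=\Gamma(G'',G),\qquad c_{11}=\eps^{-1}a_1-H'[\Psi]-c_{20}.
\end{gather*}
Here $e$ vanishes outside $(0,\tau)$, and on $(0,\tau)$ it is defined by requiring that $\tilde v$ solve \eqref{eq:microdriver}.

\begin{lem}\label{lem:e}
We have $|e|\la1$, and $|e|=\tO_r(r^{-3/2-1/28})$ for $1\le r\le\Lambda$.
\end{lem}
\begin{proof}
Every term in the definition of $e$ is $\tO(1)$ before $\tau$. Let $10T\le t<\tau$, and note that $\eps\lesssim t^{-1/2}$. Since $u=\Psi+\tilde v-\eps K_1*R(u)$ and $|\tilde v|\la t^{-1/4}$, Taylor's formula gives
\[
F^\flat(u)=a_0+a_1(\Psi+\tilde v)+\sum_{k\le3}G^{(k)}(\Psi)\frac{\tilde v^k}{k!}-\eps(F^\flat)'(Y)\,K_1*R(u)+\tO(t^{-1}).
\]
Duhamel's formula over a time interval of length $t^{1/4}$ gives
\[
\|\nabla v(t)\|_\infty\la t^{-1/8}t^{-1/4}+\eps t^{1/8}\lesssim t^{-3/8},
\]
and the same bound holds at times in $[t/2,t]$. Since $|\lL\phi|\la\eps$, the formula for $\phi$ now gives $\operatorname{Lip}\phi\la t^{-3/8}$. By \eqref{eq:H} and $|\phi-\tilde v|\la\eps$,
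\[
\eps H[Y]=\eps H[\Psi]+\eps H'[\Psi]\tilde v+\tO(t^{-7/8}).
\]
Insert these two expansions and Proposition~\ref{pr:taylor} into \eqref{eq:tildev}. On $\Omega_0$ we obtain, for every $z$,
\[
\int_{B(z,1)}|e|\la(1+|t|)^{-7/8}+\eE(z).
\]
Here $0\le\eE(z)\le1$ is $\fF_{t+CT}$-measurable and $\E_{t-CT}\eE(z)\la A:=\eps^{3/2+1/28}$. The first term also covers the times $t\le11T$, and its average over a ball of radius $r$ is $\oO(r^{-7/4})$. By Lemma~\ref{lem:mart}, the average of $\eE$ has $L^p$ norms $\tO(A+A^{1/2}r^{-1}+r^{-2})$. The complement of $\Omega_0$ contributes $\oO(\eps^\infty)$. The claim follows because $\eps\le1/r$.
\end{proof}

Let $b_j=\eps^{-1}a_j-\Gamma_j$ for $j=0,1$. Let $\X^{\rm cub}$ be obtained from $\X(a_3W_3)$ by adding $b_0+b_1\Psi$ to $c_{10}$ and $b_1$ to $c_{11}$.

\begin{thm}\label{th:close}
The drivers $\X$ and $\X^{\rm cub}$ are close.
\end{thm}
\begin{proof}
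In view of Proposition~\ref{pr:low} and \eqref{eq:Hbound}, it remains to treat $Z\in\{e,\eps\tilde h,\rho*M\}$. We must show that $Z$ is negligible of order $-\frac32$, and that $X_i\,K_r*Z$ is negligible of order $\alpha_i+\frac12$ for $i=1,2$. All these fields are $\tO(1)$ pointwise when $r\le1$, so let $r\ge1$.

Recall that $|X_i|\la1$ and $X_i=\tO_s(s^{\alpha_i})$. If $Z=\tO_s(A_s)$ and $|Z|=\tO_r(B_r)$, then for $2\le s\le r$,
\begin{equation}\label{eq:resonance}
X_i\,J_s*Z=\tO_r\big(s^{\alpha_i+2}\min(A_s,B_r)\big).
\end{equation}
The bound with $A_s$ follows from (O1)--(O3). For the bound with $B_r$, write the pairing as $\int Z(y)\,X_i(\varphi_z^rJ_s(\cdot-y))\,dy$ and apply (O5) to the second factor, with $p\ge1/\kappa$. For $s=1$ we simply have $X_i\,J_1*Z=\tO_r(B_r)$.

For $Z=e$, the claim follows from Lemma~\ref{lem:e} and \eqref{eq:resonance}. For $Z=\eps\tilde h$, \eqref{eq:hbound} gives $Z=\tO_r(r^{-2})$ and
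\[
s\min(A_s,B_r)\le\eps+\min(\eps^{2/7}/s,\ s/r)\lesssim r^{-1/2-1/7}.
\]
This suffices, because $s^{\alpha_i+1}\le r^{\alpha_i+1}$.

We turn to $M$. By Corollary~\ref{cor:char}(b), $\E_{t-T}M(t,x)=\oO(\eps^\infty)$. By the same result, $\E\prod_{j\le2p}M(t,x_j)=\oO(\eps^\infty)$ unless every $x_j$ lies within distance $4L$ of another one. In a cube of side $r$, such configurations occupy a fraction $\oO((L/r)^{3p})$ of the volume. Weighted spatial averages of $M$ at scale $r$ therefore have $L^{2p}$ norm $\tO(r^{-3/2})$. Lemma~\ref{lem:mart} then gives
\[
M=\tO_r(r^{-5/2}).
\]
In particular $\rho*M$ is negligible of order $-\frac32$. From $\lL K_s=\delta_0-\rho_s$ we get
\[
K_r*\rho=\sum_{2\le s\le r}J_s+K_1*\rho_r .
\]
The last kernel contributes $\tO_r(r^{\alpha_i-5/2})$ to $X_i\,K_r*\rho*M$.

Finally, let $Z_s=X_i\,J_s*M$ with $2\le s\le r$. By \eqref{eq:resonance}, $Z_s=\tO_r(s^{-1})$. On the other hand, $Z_s$ is adapted and $\|Z_s(z)\|_p\la s^{-1/2}$. The kernel $J_s$ vanishes on $|z|<\frac12$. So Corollary~\ref{cor:char}(b), with $z_1$ the point at which $M$ is evaluated, gives $\E_{t-s^2-T}Z_s(z)=\oO(\eps^\infty)$. By Lemma~\ref{lem:mart}, $Z_s=\tO_r(s^{1/2}/r)$. The smaller of these two bounds is at most $r^{-2/3}$, which suffices for both values of $i$.
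\end{proof}

\section{Convergence to the limit}\label{sec:limit}

We first fix the parametrisation of the limits. Let $\zeta$ be a mollified Gaussian white noise satisfying Assumption~\ref{ass:noise}, and take
\[
F(x)=\lambda W_3(x)+\eps\big(\lambda^2\Gamma_1(W_3)+b\big)x .
\]
After rescaling, \eqref{eq:general} is the standard renormalised approximation of the $\Phi^4_3$ equation. Its solutions converge up to a possible blow-up time in $\cC^\eta$ \cite{Hai14}, and by \cite{MW17} this time is almost surely infinite. We call the limit $\Phi^4_3(\lambda,b)$. In this case $u-\Psi$ solves \eqref{eq:microdriver} exactly, with the driver $\X^{\rm cub}$ for $(a_3,b_0,b_1)=(\lambda,0,b)$.

\begin{thm}\label{th:general}
Let the noise satisfy Assumption~\ref{ass:noise}. Let $F=F^{(\eps)}$ be Borel functions satisfying \eqref{eq:growth} uniformly in $\eps$, and suppose that
\[
a_3\to\lambda>0,\qquad a_2=\oO(\eps),\qquad\eps^{-1}a_1-\Gamma_1\to b,\qquad\eps^{-1}a_0-\Gamma_0=o(\eps^{1/2}).
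\]
Let $u$ be any solutions of \eqref{eq:general} satisfying \eqref{eq:data}, and let $T_0>0$. Then $u_\eps$ exists on $[0,T_0]$ with probability tending to one, and converges in law in $\cC([0,T_0],\cC^\eta)$ to the solution of $\Phi^4_3(\lambda,b)$ started from $\Phi_0$.
\end{thm}
\begin{proof}
By Theorem~\ref{th:close} and Proposition~\ref{pr:cubic}, the rescaled drivers $\X$ have norms bounded in probability. Their seven distributions converge in law, jointly with the rescaled $\Psi$ in $\cC([0,T_0],\cC^\eta)$, to the same limit as for the Gaussian cubic model above. For this limit, $T_*=\infty$ almost surely.

Apply Skorokhod's representation along subsequences, including the norms among the random variables, and then Proposition~\ref{pr:abstract}. Let $\bar v$ be the solution of \eqref{eq:driver} with the rescaled driver $\X$ and the rescaled initial datum $v(0)$. We find that $\bar v$ exists on $[0,T_0]$ with probability tending to one, and that $\sup_tt^{-\eta/2}\|\bar v(t)\|_\infty$ is bounded in probability. Moreover, the sum of $\bar v$ and the rescaled $\Psi$ converges in law to $\Phi^4_3(\lambda,b)$.

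Up to time $\eps^2\tau$, the function $\bar v$ is the rescaling of $\tilde v$. Thus, with a constant $C$ bounded in probability,
\[
\|(u-\Psi)(t)\|_\infty\le CLt^{-1/4}+\tO(\eps)\qquad(1\le t\le\tau).
\]
With probability tending to one, $\|\Psi(t)\|_\infty<L$ for all $t\le T_0/\eps^2$. On this event, \eqref{eq:data} and the equation for $v$ give $\|(u-\Psi)(t)\|_\infty\lesssim L$ for $t\le1\wedge\tau$. Both bounds are $o(L^2(1+t)^{-1/4})$, so $\tau=T_0/\eps^2$ with probability tending to one. Since $\eps^{-1/2}|u-\Psi-\tilde v|\la\eps^{1/2}$ up to time $\tau$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By the implicit function theorem, there is a smooth function $x_\theta$ with $x_0=0$ and $\partial_x^3\langle V_\theta\rangle(x_\theta)=0$. If $u$ solves \eqref{eq:micro}, then $u-x_\theta$ solves \eqref{eq:general} with
\[
F(x)=V_\theta'(x+x_\theta)-\fh-\eps x .
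\]
The quantities $a_1,a_2,a_3,\Gamma_0,\Gamma_1$ do not depend on $\fh$. For fixed $\eps$ they are continuous in $\theta$, since the derivative of $V_\theta$ can be moved onto $\psi$. For $|\theta|\le\eps^{1/2}$, Lemma~\ref{lem:coef} gives
\[
a_0=-\fh+\oO(|\theta|+\eps),\quad a_1=\beta\theta+\oO(\eps),\quad a_2=\oO(\eps),\quad a_3=\lambda+\oO(\eps^{1/2}).
\]
By Proposition~\ref{pr:constants}, $\Gamma_0=\oO(1)$ and
\[
\eps^{-1}a_1-\Gamma_1=\frac{\beta\theta}\eps-\frac{3\lambda^2}{32\pi^2}|\log\eps|+\oO(1).
\]
The intermediate value theorem gives $\theta$ of the stated form for which this equals $b$. We then choose $\fh=\oO(\eps|\log\eps|)$ so that $a_0=\eps\Gamma_0$. Theorem~\ref{th:general} applies to $u-x_\theta$, and $\eps^{-1/2}x_\theta\to0$. In the symmetric case $x_\theta=0$, $\Gamma_0=0$ and $a_0=-\fh$, so $\fh=0$.
\end{proof}

\begin{thebibliography}{LOTT24}

\bibitem[AKM19]{AKM19} S.~Armstrong, T.~Kuusi and J.-C.~Mourrat. \emph{Quantitative stochastic homogenization and large-scale regularity}. Springer, 2019.

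\bibitem[Bur73]{Bur73} D.~L.~Burkholder. Distribution function inequalities for martingales. \emph{Ann. Probab.} 1 (1973).

\bibitem[CC18]{CC18} R.~Catellier and K.~Chouk. Paracontrolled distributions and the 3-dimensional stochastic quantization equation. \emph{Ann. Probab.} 46 (2018).

\bibitem[CG16]{CG16} R.~Catellier and M.~Gubinelli. Averaging along irregular curves and regularisation of ODEs. \emph{Stochastic Process. Appl.} 126 (2016).

\bibitem[Dav07]{Dav07} A.~M.~Davie. Uniqueness of solutions of stochastic differential equations. \emph{Int. Math. Res. Not.} (2007).

\bibitem[Duc21]{Duc} P.~Duch. Flow equation approach to singular stochastic PDEs. arXiv:2109.11380.

\bibitem[EX20]{EX} D.~Erhard and W.~Xu. Weak universality of $\Phi^4_3$: polynomial potential and general smoothing mechanism. arXiv:2005.05453.

\bibitem[FG19]{FG19} M.~Furlan and M.~Gubinelli. Weak universality for a class of 3d stochastic reaction-diffusion models. \emph{Probab. Theory Related Fields} 173 (2019).

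\bibitem[GP16]{GP16} M.~Gubinelli and N.~Perkowski. The Hairer--Quastel universality result in equilibrium. arXiv:1602.02428.

\bibitem[GT26]{GT26} S.~Gabriel and M.~Tempelmayr. Weak universality for stochastic reaction-diffusion models with long-range correlated noise. arXiv:2605.28677.

\bibitem[Hai14]{Hai14} M.~Hairer. A theory of regularity structures. \emph{Invent. Math.} 198 (2014).

\bibitem[HQ18]{HQ18} M.~Hairer and J.~Quastel. A class of growth models rescaling to KPZ. \emph{Forum Math. Pi} 6 (2018).

\bibitem[HS17]{HS17} M.~Hairer and H.~Shen. A central limit theorem for the KPZ equation. \emph{Ann. Probab.} 45 (2017).

\bibitem[HX18]{HX18} M.~Hairer and W.~Xu. Large-scale behavior of three-dimensional continuous phase coexistence models. \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem[HX19]{HX19} M.~Hairer and W.~Xu. Large scale limit of interface fluctuation models. \emph{Ann. Probab.} 47 (2019).

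\bibitem[Kup16]{Kup16} A.~Kupiainen. Renormalization group and stochastic PDEs. \emph{Ann. Henri Poincar\'e} 17 (2016).

\bibitem[KWX24]{KWX} F.~Kong, H.~Wang and W.~Xu. Hairer--Quastel universality for KPZ -- polynomial smoothing mechanisms, general nonlinearities and Poisson noise. arXiv:2403.06191.

\bibitem[KZ22]{KZ} F.~Kong and W.~Zhao. A frequency-independent bound on trigonometric polynomials of Gaussians and applications. arXiv:2208.05200.

\bibitem[Le20]{Le20} K.~L\^e. A stochastic sewing lemma and applications. \emph{Electron. J. Probab.} 25 (2020).

\bibitem[LOTT24]{LOTT24} P.~Linares, F.~Otto, M.~Tempelmayr and P.~Tsatsoulis. A diagram-free approach to the stochastic estimates in regularity structures. \emph{Invent. Math.} 237 (2024).

\bibitem[MW17]{MW17} J.-C.~Mourrat and H.~Weber. The dynamic $\Phi^4_3$ model comes down from infinity. \emph{Comm. Math. Phys.} 356 (2017).

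\bibitem[SX18]{SX18} H.~Shen and W.~Xu. Weak universality of dynamical $\Phi^4_3$: non-Gaussian noise. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 6 (2018). arXiv:1601.05724.

\bibitem[Tik80]{Tik80} A.~N.~Tikhomirov. On the convergence rate in the central limit theorem for weakly dependent random variables. \emph{Theory Probab. Appl.} 25 (1980).

\bibitem[Yan23]{Yan23} K.~Yang. Hairer--Quastel universality in non-stationarity via energy solution theory. \emph{Electron. J. Probab.} 28 (2023).

\bibitem[ZZ23]{ZZ23} R.~Zhu and X.~Zhu. Weak universality of the dynamical $\Phi^4_3$ model on the whole space. \emph{Potential Anal.} 58 (2023).

\end{thebibliography}

\end{document}
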